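\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\epsilon}
\newcommand{\ex}{\operatorname{ex}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ball}{\mathcal{B}}
\newcommand{\fL}{f^{\mathrm L}}
\newcommand{\fC}{f^{\mathrm C}}
\newcommand{\fR}{f^{\mathrm R}}
\newcommand{\dsg}{\textsc{DSG}}

\title{$(1-\eps)$-approximate fully dynamic densest subgraph:\\
update time below every iterated logarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how fast the maximum subgraph density of a multigraph can be
approximated under edge insertions and deletions. For fixed $\eps>0$,
the best known amortized update time for a $(1-\eps)$-approximation is
$O(\log n)$. We reduce it to $2^{2^{O(\log^* n\,\log\log^* n)}}$, which is
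$o(\log^{(k)}n)$ for every fixed $k$, where $\log^{(k)}$ is the $k$-fold
iterated logarithm. The value is available in constant time. The data
structure is randomized, is correct with high probability against an
adaptive adversary, and assumes nothing about the density of the graph.
It also maintains an orientation whose maximum in-degree is within an
absolute constant factor of the current density. Sublogarithmic update
times for orientations were discovered only recently. They require a
bound on the arboricity in advance and lose a constant factor, and our
work removes both restrictions for the purpose of estimating density.
\end{abstract}

\section{Introduction}

The \emph{density} of a nonempty vertex set $S$ in a multigraph $G=(V,E)$
is $|E(S)|/|S|$, where $E(S)$ is the set of edges inside $S$. The
\emph{densest subgraph problem} (\dsg) asks for the largest density,
denoted $\rho(G)$. It is a basic primitive of graph mining and can be
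solved by maximum flow \cite{Gol84}. Its LP dual asks for a fractional
orientation of minimum maximum in-degree \cite{Cha00}.

In the \emph{fully dynamic} problem, edges are inserted and deleted, and
an estimate of $\rho(G)$ is needed after each update. The exact value
requires polynomial time per operation under the OMv conjecture
\cite{HKNS15}, so research has concentrated on approximations.
Bhattacharya et al.\ \cite{BHNT15} obtained the ratio $1/4-\eps$ in
polylogarithmic amortized time. Sawlani and Wang \cite{SW20} reached
$1-\eps$ with worst-case update time $O(\log^4n/\eps^6)$. Chekuri and
Quanrud \cite{CQ22} obtained amortized time $O(\log^2n/\eps^4)$ in linear
space; see also \cite{CCH+24}. The best current amortized bound,
$O(\log n/\eps^5)$, is due to De~Man, Dhulipala, Gowda and Wang
\cite{DDGW26}.

\subsection{Motivation and contribution}

These data structures certify density by comparing about $\log n$ nested
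vertex sets, and an update may have to pay for each of them. There is a
reason to suspect that this is necessary: within distance $o(\log n)$, a
dense graph of high girth looks like a tree. We show that the logarithm
can nevertheless be removed almost entirely.

\begin{theorem}\label{thm:main}
Fix $\eps\in(0,1)$ and $c\ge1$. Let $G$ be a loopless multigraph on $n$
vertices that starts without edges and undergoes at most $M\le n^c$ edge
insertions and deletions, chosen by an adaptive adversary. There is a
randomized data structure with expected total running time $O(n+MU)$,
where
\[
  U=2^{2^{O(\log^*n\,\log\log^*n)}},
\]
that with probability at least $1-n^{-c}$ holds the following after every
update:
\begin{enumerate}
\item a number between $(1-\eps)\rho(G)$ and $\rho(G)$;
\item an explicit orientation of $G$ with maximum in-degree at most
  $2^{11}\rho(G)$.
\end{enumerate}
On request, with high probability, it lists a subgraph $H$ of density at
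least $(1-\eps)\rho(G)$ in time $|E(H)|\cdot n^{o(1)}$.
\end{theorem}

In particular, the amortized update time is $o(\log^{(k)}n)$ for every
fixed $k$. We know of no earlier sublogarithmic bound for any constant
approximation of $\rho(G)$, or for an orientation that follows the current
density.

The theorem concerns the dependence on $n$. Our dependence on $\eps$ is
far from polynomial, the constants are impractical, and listing a subgraph
is slower than in \cite{CQ22}. We do not know whether constant update time
is possible, or whether the bound can be made deterministic or worst-case.

\subsection{Technical overview in the context of related work}

Brodal and Fagerberg \cite{BF99} orient a graph of arboricity at most
$\alpha$ by reversing the edges of any vertex that holds too many. They
proved that $O(\log n)$ reversals per update keep the degrees
$O(\alpha)$. Hiken and Wein \cite{HW26} recently improved this to
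$O(\alpha\log\log n)$, and Dhulipala \cite{Dhu26} to $O(\log\log n)$.
Marques Domingues, Erman, Nguyen and Solomon \cite{MENS26} obtained
$O_k(\log^{(k)}n)$ reversals with degrees $O_k(\alpha)$, for every fixed
$k$. These results assume that the arboricity never exceeds a given
$\alpha$, so they do not estimate the density. Three obstacles separate
them from Theorem~\ref{thm:main}.

\paragraph{Precision.}
We use a fractional version of the Brodal--Fagerberg rule, in which an
overloaded vertex \emph{pushes} away a small part of some of its edges.
Instead of constructing an offline orientation to compare with, we argue
on the dual side. Every vertex and edge has a \emph{clock} that records
its activity. We prove that if the clocks advance much faster than the
updates, then many snapshots of the graph contain subgraphs whose density
is within $1-\eps$ of the load threshold. The proof reduces a time line of
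length $N$ to one of length $\log N$. The idea of treating depth in a
hierarchy of time intervals as a new time axis, with vertices renamed
along paths, appears in \cite{MENS26}. Our task is to lose only a factor
$1+o(1)$ in each reduction.

\paragraph{Noticing a dense subgraph.}
If the density is close to the threshold, pushing can be slow without
getting stuck. We must detect this while the responsible subgraph still
exists. We show that it can be found near the edges pushed in some dyadic
window of time, and that it is not much smaller than that window.
Examining all windows would cost a logarithmic factor. Instead we test
long windows by sampling, in time much less than their length, and
handle short windows with word-level parallelism. A positive test
certifies density for enough future updates to pay for the next test, and
pushing is suspended until then.

\paragraph{Unknown density.}
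Running one copy per guess of $\rho(G)$ would cost another logarithmic
factor. We maintain a coarse orientation in which every vertex has its own
capacity. An edge is given only to the constantly many copies whose guess
is comparable to the capacity of its head.

\subsection{Other related work}

Our tests run the multiplicative weights algorithm of Bahmani, Goel and
Munagala \cite{BGM14}, in the distributed form of Su and Vu \cite{SV20},
and simulate it locally in the manner of Parnas and Ron \cite{PR07}.
Recursions that pass from the leaves of a binary tree to its depths are
also used to compute interior points with differential privacy
\cite{BNS13,CLNSS23}, and they influenced the proof in
Section~\ref{sec:clocks}.

\paragraph{Organization:}
Section~\ref{sec:prelim} collects notation and a local algorithm.
Section~\ref{sec:clocks} proves the inequality for clocks.
Section~\ref{sec:threshold} uses it to compare $\rho(G)$ with a fixed
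threshold, and Section~\ref{sec:general} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We work on a word RAM with $\Theta(\log n)$-bit words and use hashing for
dictionaries. Every insertion creates a new edge, even if the same pair
was inserted before. Put $K=\max\{100,\lceil18/\eps\rceil\}$ and
$\delta=1/K$. Outside Section~\ref{sec:clocks}, hidden constants may depend
on $K$ and $c$, and $n$ is sufficiently large. ``With high probability''
means with error $n^{-c'}$ for a constant $c'$ of our choice. We write
$x^+=\max\{x,0\}$.

\subsection{Excess and cores}

For an edge set $H$, let $V(H)$ be its set of endpoints. The \emph{excess}
of an edge set $A$ at $\lambda>0$ is
\[
  \ex_\lambda(A)=\max_{H\subseteq A}\bigl(|H|-\lambda|V(H)|\bigr)\ge0.
\]
It is positive exactly when $A$ has a subgraph of density more than
$\lambda$. It is monotone in $A$, changes by at most one per update, is
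additive over vertex-disjoint sets, and does not increase when vertices
are split. By max-flow min-cut, the edges of $A$ can be assigned
fractionally to their endpoints so that each vertex receives at most
$\lambda$ and a total of $\ex_\lambda(A)$ is left unassigned.

An edge set $C$ is a \emph{$\lambda$-core} if every $X\subseteq V(C)$ is
incident to at least $\lambda|X|$ edges of $C$. A set $H$ attaining
$\ex_\lambda(A)$ is a $\lambda$-core, since otherwise deleting some $X$
would improve it. The union of two $\lambda$-cores $C,C'$ is a
$\lambda$-core: count edges of $C$ at $X\cap V(C)$ and edges of $C'$ at
$X\setminus V(C)$, and note that the latter are not in $C$.

\subsection{Dyadic windows}\label{sec:dyadic}

Let $N=2^L$. The elements of $[N]$ are \emph{steps}, and \emph{boundary}
$t\in[N-1]$ lies between steps $t$ and $t+1$. Let $w(t)$ be the largest
power of two dividing $t$, and define the intervals of steps
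\[
  I(t)=(t-w(t),\,t],\qquad J(t)=(t,\,t+w(t)],\qquad Y(t)=I(t)\cup J(t).
\]
The $Y(t)$ are the dyadic intervals of length at least two. Make $t-w(t)$
the \emph{parent} of $t$ whenever it is positive. In the resulting forest
the \emph{depth} of $t$ is its number of binary ones, which lies in $[L]$.
Three facts follow from the binary expansion.
\begin{itemize}
\item Along a downward path the intervals $I(\cdot)$ are consecutive.
  Along the path from a root to $t$ they partition $[t]$.
\item If $t'$ is a proper descendant of $t$, then $Y(t')\subseteq J(t)$.
\item Incomparable boundaries have disjoint intervals $J(\cdot)$.
\end{itemize}
For $h\colon[N]\to\mathbb R_{\ge0}$ we write $h(I)=\sum_{i\in I}h(i)$ and
$|h|=h([N])$. By the last two facts, for $x>0$ the set
$\{t:h(J(t))>x\}$ is closed under taking ancestors and has at most $|h|/x$
leaves.

\subsection{A covering process}

The process takes an edge set $A$, a set $Z$ of \emph{free} vertices, a
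budget $\gamma>0$ and a number of rounds $T$. In each round, every
non-free vertex sorts its edges in increasing order of the total amount
they received in earlier rounds, with ties broken by a fixed order. It
gives $\min\{1,(\gamma-j)^+\}$ to the edge in position $j=0,1,\dots$. An
edge is \emph{uncovered} if it receives at most $(1-2\delta)T$ in total.
Whether it is uncovered depends only on the edges within $T$ hops, where a
hop passes through a non-free vertex.

\begin{lemma}\label{lem:cover}
\emph{(a)} Every $H\subseteq A$ has at least
$|H|-\gamma|V(H)|/(1-2\delta)$ uncovered edges.

\emph{(b)} Suppose that $A$ can be assigned fractionally to non-free
endpoints, at most $\gamma$ to each, leaving a total of $\xi$ unassigned.
Then at most $|A|e^{-\delta^2T/4}+T\xi$ edges are uncovered.
\end{lemma}

\begin{proof}
Part (a) holds because $H$ receives at most $T\gamma|V(H)|$ in total.

For (b), after $j$ rounds let $z_e$ be $(1-\delta)j-\delta T$ minus the
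amount $e$ has received. Let $\phi(z)=e^{\delta z/4}$ for $z\le0$ and
$\phi(z)=1+\delta z/4$ for $z>0$. The derivative $\phi'$ is nondecreasing
and at most $1$, and $\ln\phi'$ is $(\delta/4)$-Lipschitz. Hence
$\phi(z+x)-\phi(z)\le\phi'(z)(x+\delta)$ for $|x|\le2$. A round in which
each $e$ receives $g_e$ therefore increases $\sum_e\phi(z_e)$ by at most
$\sum_e\phi'(z_e)(1-g_e)$. Every vertex spends its budget so as to maximize
$\sum_e\phi'(z_e)g_e$. Comparing with the given assignment shows that the
increase is at most $\xi$. The sum starts at $|A|e^{-\delta^2T/4}$, and an
uncovered edge ends with $\phi(z_e)\ge1$.
\end{proof}

\section{An inequality for clocks}\label{sec:clocks}

A \emph{system} on $[N]$ is a loopless multigraph in which every vertex
and edge $x$ has a \emph{clock} $h_x\colon[N]\to[0,1]$, such that
\begin{equation}\label{eq:dom}
  h_e(I)\le h_v(I)+1
  \qquad\text{for every edge $e$, endpoint $v$ of $e$, and interval $I$.}
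\end{equation}
An edge is \emph{active} at the steps where its clock is positive. Each
edge may also carry up to ten \emph{gauges}. A gauge is a pair $(\mu,D)$
with $\mu\colon[N]\to\mathbb R_{\ge0}$ and $D\ge0$. An edge $e$ is
\emph{admissible} at boundary $t$ if
\begin{enumerate}
\item[(A1)] it is active at some step $\le t$, at some step $>t$, and at
  some step of $Y(t)$; and
\item[(A2)] each of its gauges satisfies $\mu(Y(t))>D$ or
  $\mu([a,t])\le D$, where $a$ is the last step $\le t$ at which $e$ is
  active.
\end{enumerate}
Let $E_t$ be the set of edges admissible at $t$. Gauges will later ensure
that a data structure can find these edges. Write $H_E=\sum_e|h_e|$ and
$H_V=\sum_v|h_v|$, and let $m$ be the number of edges of the system.

\begin{theorem}\label{thm:clock}
For every $\eta\in(0,1]$ and every power of two $N\ge16$ there is a number
$F=\exp\bigl((\log^*N/\eta)^{O(\log^*N)}\bigr)$ such that every system on
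$[N]$ and every $\lambda>0$ satisfy
\[
  H_E\le(1+\eta)\,\lambda H_V+F\Bigl(m+\sum_t\ex_\lambda(E_t)\Bigr).
\]
\end{theorem}

\subsection{High-level overview}

Call $N$ \emph{$(\theta,F)$-good} if the inequality of
Theorem~\ref{thm:clock} always holds with $\theta$ in place of $1+\eta$.
Every $N$ is $(1,N)$-good, since $|h_e|\le N$. The theorem follows by
iterating the next lemma.

\begin{lemma}\label{lem:step}
Let $A\ge100$ be an integer, let $N\ge8$, and let $N'$ be the least power
of two with $N'\ge\log N$. If $N'$ is $(\theta,F')$-good with
$\theta,F'\ge1$, then $N$ is $(\theta e^{12/A},4R^{A+1})$-good, where
$R=c_0AF'\log^*N$ and $c_0$ is an absolute constant.
\end{lemma}

Indeed, $k=O(\log^*N)$ applications lead from a length of at most $4$ to
$N$. With $A=\max\{100,\lceil24k/\eta\rceil\}$ we get
$\theta\le e^{\eta/2}\le1+\eta$ and $\ln F\le A^{O(k)}$.

To prove the lemma, we move the mass of every clock to boundaries and
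split it into left, central and right parts. The central part of an edge
is essentially bounded by that of its endpoints at each boundary
separately. For the left part, such a bound holds only when summed along
downward paths of the forest. We turn these paths into a system on $[N']$
and apply the hypothesis. The right part is symmetric.

For the rest of the section fix a system and $\lambda$. Put
$X=\sum_t\ex_\lambda(E_t)$ and $B=R^{A+1}$, where $c_0$ is sufficiently
large.

\subsection{Splitting the clocks}

Edges use the parameters $(B_x,\beta_x)=(B,A)$ and vertices use
$(B_x,\beta_x)=(B-A-1,\,A+1)$. For a vertex or edge $x$ and a boundary $t$,
write $a_x=h_x(I(t))$ and $b_x=h_x(J(t))$. Let $\fL_x(t)$, $\fC_x(t)$ and
$\fR_x(t)$ be the lengths of the intersections of $[B_x-b_x,\,a_x]$ with
\[
  [0,\beta_x],\qquad[\beta_x,B_x-\beta_x],\qquad[B_x-\beta_x,B_x],
\]
respectively. Their sum is
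$\min\{a_x,B_x\}+\min\{b_x,B_x\}-\min\{a_x+b_x,B_x\}$. This telescopes over
the dyadic intervals, so
\begin{equation}\label{eq:total}
  |h_x|-B\le|\fL_x|+|\fC_x|+|\fR_x|\le|h_x|.
\end{equation}

\begin{lemma}\label{lem:central}
$\sum_e|\fC_e|\le\lambda\sum_v|\fC_v|+3H_E/A+BX$.
\end{lemma}

\begin{proof}
Explicitly,
$\fC_x(t)=\min\{a_x+b_x-B_x,\ a_x-\beta_x,\ b_x-\beta_x,\
B_x-2\beta_x\}^+$. Let $v$ be an endpoint of $e$. By \eqref{eq:dom}, each
of the first three terms for $v$ is at least the same term for $e$ minus
$2$. The fourth term for $v$ is at least $1-1/A$ times that for $e$. So
\[
  y_e(t):=(1-1/A)(\fC_e(t)-2)^+\le\fC_v(t).
\]
If $\fC_e(t)>0$, then both halves of $Y(t)$ have $h_e$-mass more than $A$.
This has two consequences. First, $e\in E_t$, because the step $a$ in (A2)
lies in $Y(t)$. Second, there are at most $|h_e|/A$ such $t$, since they
are the branching nodes of the binary tree formed by the dyadic intervals
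of mass more than $A$. Hence $|\fC_e|\le|y_e|+3|h_e|/A$.

For $0<z<B$, the edges with $y_e(t)>z$ lie in $E_t$, and their endpoints
have $\fC_v(t)>z$. Integrating over $z$ gives
$\sum_ey_e(t)\le\lambda\sum_v\fC_v(t)+B\ex_\lambda(E_t)$. Now sum over $t$.
\end{proof}

For the left parts, let $\mathcal T_e=\{t:h_e(J(t))>B-A\}$ and
$\mathcal T_v=\{t:h_v(J(t))>B-A-1\}$. Each $\mathcal T_x$ is closed under
ancestors and has at most $2|h_x|/B$ leaves. The function $\fL_e$ vanishes
outside $\mathcal T_e$, and $\mathcal T_e\subseteq\mathcal T_v$ for both
endpoints $v$ of $e$.

\begin{lemma}\label{lem:path}
If $v$ is an endpoint of $e$ and $\Pi$ is a downward path in
$\mathcal T_e$, then $\fL_e(\Pi)\le\fL_v(\Pi)+1$.
\end{lemma}

\begin{proof}
On $\Pi$ we have $\fL_e\le\min\{a_e,A\}$ and $\fL_v=\min\{a_v,A+1\}$.
Suppose that $j$ nodes of $\Pi$ have $a_v>A+1$. Each of them has
$\fL_e\le\fL_v-1$. The other nodes form at most $j+1$ subpaths. On each
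subpath the intervals $I(\cdot)$ are consecutive, so by \eqref{eq:dom} the
sum of $\fL_e$ exceeds that of $\fL_v$ by at most $1$.
\end{proof}

\subsection{A system on the depths}

\begin{lemma}\label{lem:left}
$\sum_e|\fL_e|\le\theta\lambda\bigl(\sum_v|\fL_v|+H_V/A\bigr)+3H_E/A+BX$,
and the same holds for $\fR$.
\end{lemma}

\begin{proof}
We construct a system on $[N']$ whose steps are depths. Its edges are
downward paths in the sets $\mathcal T_e$. Its vertices, called
\emph{names}, are downward paths in the sets $\mathcal T_v$.

\smallskip\noindent\emph{Edge paths.}
Partition each $\mathcal T_e$ into downward paths, one per leaf. Along such
a path $\mu(Y(t))$ is nonincreasing for every gauge $(\mu,D)$. Cut the path
where this value drops to $D$ or below. This leaves at most $22H_E/B$
\emph{edge paths} in total. They have the following property.
\begin{quote}
$(*)$ If $t'$ and $t$ lie on one edge path of $e$, with $t'$ above or
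equal to $t$, and $\fL_e(t')>0$, then $e\in E_t$.
\end{quote}
To see this, note that $e$ is active in $I(t')$ and in $J(t)$, which gives
(A1). Moreover $[a,t]\subseteq Y(t')$. If $\mu(Y(t))\le D$, then
$\mu(Y(t'))\le D$ because there is no cut between them. This gives (A2).

\smallskip\noindent\emph{Strands.}
Give each node of $\mathcal T_v$ its Strahler order. Leaves have order
$0$. If the largest order among the children of a node is $i$, the node
has order $i$ when one child attains it, and $i+1$ otherwise. Orders are
at most $L$ and do not increase downward. The nodes of order $i$ form
pairwise incomparable downward paths, called \emph{strands}, each above at
least $2^i$ leaves. So there are at most $2^{1-i}|h_v|/B$ strands of order
$i$.

\smallskip\noindent\emph{Choosing a scale.}
For each endpoint $v$ of $e$, the strands of $\mathcal T_v$ divide each
edge path of $e$ into \emph{$v$-runs}. The mass of a run is its total
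$\fL_e$, so all runs together have mass at most $2H_E$. Among the $A$
values $b=(A+1)R^j$ with $0\le j<A$, choose one for which the runs of mass
in $(b,bR]$ have total mass at most $2H_E/A$. Replace $\fL_e$ by zero on
those runs. Call a run \emph{heavy} if its original mass exceeds $bR$.
There are at most $2H_E/(bR)$ heavy runs, and every other run now has mass
at most $b$. Note that $b\le B/R$.

\smallskip\noindent\emph{Names.}
Each strand $\sigma$ of $\mathcal T_v$, say of order $i$, gives two names
for $v$. The \emph{short} name is $\sigma$ itself, with mass $\fL_v$. The
\emph{long} name consists of $\sigma$ and its ancestors of order at most
$i+2^{i/2}$. It meets at most $1+2^{i/2}$ strands, and has mass $b$ at its
first node on each of them. The short names have total mass at most
$\sum_v|\fL_v|$. The long names have total mass at most
\[
  b\sum_v\sum_{i\ge0}2^{1-i}\,\frac{|h_v|}{B}\,(1+2^{i/2})
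  \le\frac{12H_V}{R}\le\frac{H_V}{A}.
\]

\smallskip\noindent\emph{Pieces.}
Fix an edge path and an endpoint $v$. Make each heavy $v$-run a part of
its own, and give it the short name of its strand. Divide each remaining
stretch from the bottom upward, as follows. Take the long name of the
strand of the lowest unassigned node, and give it to all unassigned nodes
of the stretch that it contains. Successive parts start at orders $i,i'$
with $i'>i+2^{i/2}$, so a stretch has $O(\log^*N)$ parts.

On every subpath of a part, the mass of $e$ is at most the mass of the
name plus $b$. For a short name this is Lemma~\ref{lem:path}. For a long
name, a subpath that meets $j+1$ strands has edge mass at most $(j+1)b$
and name mass at least $jb$.

Take the common refinement of the divisions for the two endpoints, and
call its elements \emph{pieces}. Their number is
\[
  m'=O(\log^*N)\Bigl(\frac{H_E}{B}+\frac{H_E}{bR}\Bigr),
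  \qquad\text{so}\qquad bF'm'\le\frac{H_E}{A}
\]
by the choice of $R$.

\smallskip\noindent\emph{Applying the hypothesis.}
Regard each piece as an edge joining its two names. Index masses by depth
and divide them by $b$. The values lie in $[0,1]$ and satisfy
\eqref{eq:dom}, so we have a system on $[N']$, which we give no gauges.

A piece admissible at boundary $d$ has a node $t$ of depth $d$, and has
mass at or above $t$. By $(*)$ its original edge lies in $E_t$. Its two
names also contain $t$, so admissible pieces at different nodes of depth
$d$ share no name.The admissible pieces at $t$ therefore form a subgraph of $E_t$ with some
vertices split. Hence the excesses of the new system sum to at most $X$.
Apply the hypothesis on $N'$ and multiply by $b$:
\[
  \sum_e|\fL_e|-\frac{2H_E}{A}
  \le\theta\lambda\Bigl(\sum_v|\fL_v|+\frac{H_V}{A}\Bigr)+bF'(m'+X).
\]
Since $bF'\le B$, this proves the claim for $\fL$.

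For $\fR$, reverse time, which exchanges $I$ with $J$. Only $(*)$ needs to
be checked again. Now $e$ is active in $I(t)$, and in $J(t')$ for some
$t'\ge t$. This gives (A1), and (A2) holds because $a\in Y(t)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:step}]
Add the three inequalities of Lemmas~\ref{lem:central} and~\ref{lem:left}
and use \eqref{eq:total}. The result is
\[
  (1-9/A)H_E\le\theta(1+2/A)\lambda H_V+Bm+3BX.
\]
For $A\ge100$ we have $(1+2/A)/(1-9/A)\le e^{12/A}$ and $3/(1-9/A)\le4$.
\end{proof}

\section{Data structure for a fixed threshold}\label{sec:threshold}

From now on $N=2^L$ is a sufficiently large polynomial in $n$, and $F$ is
the number from Theorem~\ref{thm:clock} for $\eta=\delta$. Thus
$F=2^{2^{O(\log^*n\,\log\log^*n)}}$; in particular $F=o(\log\log n)$.

\begin{theorem}\label{thm:threshold}
Let $\lambda\in[1/2,n^{O(1)}]$ be a multiple of $\delta/4$. There is a data
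structure that answers \textsc{sparse} or \textsc{dense} after each of at
most $n^{O(1)}$ adaptively chosen updates. It takes polylogarithmic time
to initialize and $O(F)$ expected amortized time per update. The answer
\textsc{sparse} always implies $\rho(G)\le(1+4\delta)\lambda$. With high
probability, every answer \textsc{dense} implies
$\rho(G)>(1-12\delta)\lambda$, and a subgraph $H$ of density more than
$(1-12\delta)\lambda$ can then be listed in time $|E(H)|\cdot n^{o(1)}$.
\end{theorem}

\subsection{High-level overview}

Put
\[
  \Delta=(1+4\delta)\lambda,\quad\lambda_0=(1-10\delta)\lambda,\quad
  \lambda_1=(1-12\delta)\lambda,\quad\kappa=\lfloor\Delta K\rfloor+1,
\]
so that $\lambda\le\kappa\le2K\lambda$.

\paragraph{Pushes.}
Each edge has $K$ tokens, divided between its endpoints. A new edge places
them arbitrarily. A vertex is \emph{overloaded} if it holds more than
$\Delta K$ tokens. If no vertex is overloaded, then $\rho(G)\le\Delta$.

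A \emph{push} at an overloaded vertex $v$ selects edges that have a token
at $v$, until the selected edges have more than $\Delta K$ tokens there.
It then moves one token of each selected edge to the other endpoint. We
say that these edges are \emph{touched}. There are at most $\kappa$ of
them, and the push takes $O(\kappa)$ time. The pushes are the steps
$1,2,\dots$, and $W$ denotes their number. If $W$ ever reaches $N-1$, the
data structure stops and we count this as an error.

\paragraph{Logs.}
Each step has $\kappa$ \emph{slots}, in which it records the edges it
touches. Each vertex also appends the touches of its incident edges to an
array, its \emph{log}. A record is \emph{live} if it is the latest touch
of an edge that is still present. An edge is \emph{$D$-recent} at $v$ if
its live record is among the last $D\kappa$ records in the log of $v$.
Both properties can be tested in constant time.

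\paragraph{The main loop.}
The routine $\mathrm{wait}(x,k)$ reports the answer $x$ until $k$ further
updates have arrived, and only then applies them. The data structure
repeats the following.
\begin{enumerate}
\item While no vertex is overloaded, call
  $\mathrm{wait}(\textsc{sparse},1)$.
\item Push at an overloaded vertex. Let this be step $t$.
\item While $\mathrm{check}(t)$ accepts, call
  $\mathrm{wait}(\textsc{dense},\mathrm{pause}(t))$.
\end{enumerate}
The check depends on the \emph{size} $s=s(t)=\kappa w(t)$. Let
$z_0=(\log n)^{1/2}$ and $z_1=(\log n)^{1.01}$. Boundary $t$ is
\emph{tiny} if $2s\le z_0$, \emph{short} if $z_0<2s\le z_1$, and
\emph{long} otherwise.

\subsection{Checking tiny and short boundaries}

Let $A_j$ be the set of edges with a live record in the last $z_j/\kappa$
steps, so that $|A_j|\le z_j$. When $\kappa\le z_1$, we keep the slots of
the last $z_1/\kappa$ steps in a packed circular buffer. Their endpoints
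get temporary names of $O(\log\log n)$ bits from a reference-counted pool.
This costs $O(1)$ per touch or deletion. A block of $(\log n)^{0.99}$
records has $o(\log n)$ bits. So any polynomial-time function of a constant
number of blocks can be read from a table of size $n^{o(1)}$, computed
once.

At a tiny boundary, the check accepts if $\ex_\lambda(A_0)>0$. This takes
one lookup, and $\mathrm{pause}(t)=1$.

At a short boundary, run the covering process on $A_1$ with no free
vertices, budget $\lambda_0$ and $\lceil4K^2\ln z_1\rceil$ rounds. Accept
if more than $(\log n)^{1/3}$ edges are uncovered, and let
$\mathrm{pause}(t)=\lfloor(\log n)^{1/4}\rfloor$. By Lemma~\ref{lem:cover},
\[
  \text{rejection implies }\ex_\lambda(A_1)\le(\log n)^{1/3},\qquad
  \text{acceptance implies }\ex_{\lambda_0}(A_1)>(\log n)^{1/4}.
\]
To run a round, we need the position of every edge at each of its
endpoints. The amounts received have $O(\log\log n)$ bits and are stored
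with the records. For each pair of blocks, one lookup counts how many edges
of the second block precede each edge of the first, and another adds these
counts to the totals. The check therefore takes $O((\log n)^{0.05})$ time.

In both cases \textsc{dense} remains correct throughout the pause, and a
dense subgraph can be extracted from $A_0$ or $A_1$ in polylogarithmic
time.

\subsection{Checking long boundaries}

Let $\ell_0=\lceil(\log\log n)^5\rceil$. Put $\ell=\ell_0$ if
$s\le2^{\ell_0}$, and $\ell=L$ otherwise. Write $w=w(t)$ and define
\begin{gather*}
  P=\ell^3,\qquad D_0=4KP,\qquad r=\lceil2K\ln(2P)\rceil,\qquad
  Q=(r+1)(32K^3P^2)^r,\\
  D_1=Q^8,\qquad T=\lceil28K^2\ln Q\rceil,\qquad p=\min\{1,Q/\lambda\}.
\end{gather*}
Both $\log Q$ and $T$ are $O(\log^2\ell)$, and $Q$ exceeds every fixed
power of $\ell$. Our choice of $\ell_0$ and $z_1$ guarantees that
\begin{equation}\label{eq:room}
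  Q^{O(T)}\log n=e^{O(\log^4\ell)}\log n\le s/Q^4
\end{equation}
for both values of $\ell$. Let $\mathrm{pause}(t)=\lfloor s/(2Q^4)\rfloor$.

\paragraph{Walks.}
A \emph{seed} is an edge with a live record in a step of $I(t)$. A
\emph{move} from an edge $e$ picks a uniform endpoint $v$ and a uniform
position among the last $D_0\kappa$ of its log, padded if necessary. If $e$
is $D_0$-recent at $v$ and the record is live, the move leads to the
recorded edge. Otherwise it fails. The transition probabilities are
symmetric. A \emph{walk} makes a uniformly random number of moves from
$\{0,\dots,r\}$, and fails if one of them fails. Let $\pi(e)$ be the
probability that a walk from $e$ ends at a seed.

A \emph{draw} picks one of the $s$ slots of $I(t)$ uniformly. If it holds
a live record, the draw returns the end of a walk from that edge. By
symmetry a draw returns $e$ with probability $\pi(e)/s$. So
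$\sum_e\pi(e)\le s$, and the \emph{ball}
$\ball=\{e:\pi(e)\ge Q^{-3}\}$ has at most $Q^3s$ edges.

\paragraph{The check.}
All random choices are made afresh.
\begin{enumerate}
\item Make $\lfloor w/Q^5\rfloor$ draws, and let $Z$ be the set of
  endpoints of the edges returned. Call an edge \emph{eligible} if it has
  a live record and is $D_1$-recent at each endpoint outside $Z$.
\item Let $A$ denote the random set that contains each eligible edge $e$
  independently, provided that (i) a coin of bias $p$ lands heads, and
  (ii) at least $Q$ out of $Q^3$ walks from $e$ end at seeds. A
  \emph{probe} draws an edge $e$ and takes a new copy of $A$, conditioned
  on the coin of $e$ landing heads. It \emph{succeeds} if $e\in A$ and $e$
  is uncovered by the covering process on $A$ with free set $Z$, budget
  $p\lambda_0$ and $T$ rounds. A failed draw gives an unsuccessful probe.
\item Make $\Theta(Q^2\log n)$ probes. Accept if at least a $2/Q^2$
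  fraction succeed.
\end{enumerate}
Given $Z$, a probe succeeds with probability
\begin{equation}\label{eq:psi}
  \psi=\frac1{ps}\sum_e\pi(e)\Pr[e\in A\text{ and $e$ is uncovered}].
\end{equation}
With high probability the check accepts if $\psi\ge4/Q^2$ and rejects if
$\psi\le1/Q^2$.

Condition (ii) has probability at least $1-\delta$ when $\pi(e)\ge1/Q$.
For $e\notin\ball$ it has probability at most
$(Q^3\pi(e))^Q/Q!\le\pi(e)/Q^5$. Consequently
\begin{equation}\label{eq:size}
  \EE|A\setminus\ball|\le ps/Q^5,\qquad\EE|A|\le2pQ^3s.
\end{equation}

\begin{lemma}\label{lem:time}
A long check takes $O(s/Q^4)$ expected time.
\end{lemma}

\begin{proof}
Choosing $Z$ takes $O(rw/Q^5)$ time. A probe reveals $A$ only within $T$
hops of $e$. To \emph{scan} a non-free vertex $v$, select each of the last
$D_1\kappa$ positions of its log with probability $p$. We skip from one
selected position to the next using geometric random variables, in $O(1)$
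expected time each \cite{BF13}. The selection determines the coin of each
edge, unless that coin is already known. The coin is known if the edge is
$e$, or if the edge is $D_1$-recent at its other endpoint and that
endpoint was scanned earlier. Edges whose coins landed heads are remembered
at both endpoints. For each of them we test eligibility and condition (ii)
once.

Since $p\kappa\le2KQ$, a scan takes $Q^{O(1)}$ expected time. Summing over
simple paths shows that the expected number of scans is $Q^{O(T)}$. Using
linear-time selection, each round of the covering process is simulated in
time linear in the revealed graph. Now apply \eqref{eq:room}.
\end{proof}

\begin{lemma}\label{lem:sound}
If $\ex_{\lambda_1}(\ball)\le s/Q^4$, the check rejects with high
probability.
\end{lemma}

\begin{proof}
Fix $Z$, and fix a fractional assignment of $\ball$ that gives at most
$\lambda_1$ to each vertex and leaves at most $s/Q^4$ unassigned. Restrict
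it to $A$, and let $x_v$ be the amount that $v$ then receives. Discard
what is assigned to $Z$, and what is assigned to vertices with
$x_v>p\lambda_0$.

If $p=1$, no vertex has $x_v>p\lambda_0$. Otherwise $p\lambda=Q$, and
$x_v$ is a sum of independent terms in $[0,1]$ with mean at most
$(1-12\delta)Q$. Conditioning on each term in turn and applying a Chernoff
bound gives
\[
  \EE\bigl[x_v\mathbf 1(x_v>p\lambda_0)\bigr]
  \le\EE[x_v]\Pr[x_v>p\lambda_0-1]\le e^{-\Omega(Q)}\EE[x_v].
\]
We also have $\lambda|Z|\le2s/Q^5$. So by \eqref{eq:size}, the unassigned
total $\xi$ satisfies
\[
  \EE\xi\le\frac{ps}{Q^4}+\frac{ps}{Q^5}+\frac{2ps}{Q^5}
  +e^{-\Omega(Q)}\,2pQ^3s\le\frac{3ps}{Q^4}.
\]
By Lemma~\ref{lem:cover}(b), the expected number of uncovered edges is at
most $2pQ^3s\cdot Q^{-7}+3Tps/Q^4\le ps/Q^2$. Since $\pi\le1$,
\eqref{eq:psi} gives $\psi\le1/Q^2$.
\end{proof}

Thus, with high probability, after every acceptance the undeleted part of
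$\ball$ has excess at least $s/(2Q^4)$ at $\lambda_1$ throughout the pause.
So the answer \textsc{dense} is correct. To list a subgraph during the
pause, make $O(sQ^3\log n)$ draws, which return all of $\ball$ with high
probability. Discard the edges whose deletions are pending, and compute a
set $H$ attaining the excess at $\lambda_1$ by one minimum cut. This takes
$(sQ^3\log n)^{1+o(1)}$ time \cite{CKL+22}. That is $|H|\cdot n^{o(1)}$,
because $|H|\ge s/(2Q^4)$ and $Q=n^{o(1)}$.

We now describe what the check is guaranteed to find. A \emph{witness} is
a $\lambda$-core $C$ of present edges with the following properties.
\begin{itemize}
\item Every edge of $C$ has a live record, $|C|\le2s$, and $C$ contains at
  least $s/P$ seeds.
\item For $j=0,1$ there is a set $X_j$ of at most $4w/D_j$ vertices such
  that every edge of $C$ is $D_j$-recent at each endpoint outside $X_j$.
\end{itemize}
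Whether a witness exists is determined by the state before the check.

\begin{lemma}\label{lem:complete}
If a witness exists, the check accepts with probability at least
$1-Q^{-9}$.
\end{lemma}

\begin{proof}
Put $\tau=\delta/(2P)$. Let $C_0$ be the set of seeds in $C$. Given $C_i$,
let $V_i$ be the set of vertices outside $X_0$ that have at least
$\tau\lambda$ edges in $C_i$. Let $C_{i+1}$ consist of $C_i$ and all edges
of $C$ incident to $V_i$.

Let $\sigma_i(e)$ be the sum, over $j\le i$, of the probability that $j$
moves lead from $e$ to a seed. All edges of $C$ at a vertex of $V_i$ are
$D_0$-recent there. So from such an edge, one move leads into $C_i$ with
probability at least $\tau\lambda/(2D_0\kappa)\ge1/(32K^3P^2)$. By
induction $\sigma_i\ge(32K^3P^2)^{-i}$ on $C_i$. Hence $\pi\ge1/Q$ on
$C_r$.

Since $(1+\delta)^r>2P\ge|C|/|C_0|$, some $i<r$ has
$|C_{i+1}|\le(1+\delta)|C_i|$. Write $k=|C_i|\ge s/P$. The core property
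gives $\lambda|V_i|\le|C_{i+1}|$. Also $\lambda|X_0|\le4s/D_0\le\delta k$.
Therefore
\[
  \lambda|V_i\cup X_0|\le(1+2\delta)k.
\]
We remove three sets of edges from $C_i$.
\begin{enumerate}
\item Edges with an endpoint outside $V_i\cup X_0$. Since
  $|V(C)|\le2s/\lambda$, there are at most $2\tau s\le\delta k$ of these.
\item Edges at vertices of $X_1$ whose degree in $C_i$ is less than
  $Q^7\kappa$. There are at most $4s/Q\le\delta k$ of these.
\item Edges at vertices outside $Z$ whose degree in $C_i$ is at least
  $Q^7\kappa$. Such a degree is possible only if $w\ge Q^5$. In that case
  there are at least $w/(2Q^5)$ draws, and each hits a given vertex of
  such degree with probability at least $Q^6/w$. So the vertex misses $Z$
  with probability at most $e^{-Q/2}$. By Markov's inequality, we remove
  more than $\delta k$ edges with probability at most
  $2Ke^{-Q/2}\le Q^{-10}$.
\end{enumerate}
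Outside this last event, the remaining set $H$ has at least
$(1-3\delta)k$ edges. All of them are eligible and have $\pi\ge1/Q$. By
Lemma~\ref{lem:cover}(a), the expected number of uncovered edges in
$H\cap A$ is at least
\[
  p(1-\delta)(1-3\delta)k-\frac{p(1-10\delta)(1+2\delta)k}{1-2\delta}
  \ge\delta pk.
\]
By \eqref{eq:psi}, $\psi\ge\delta/(PQ)\ge4/Q^2$.
\end{proof}

\subsection{Running time analysis}

Let $M'$ be the number of updates received. We define a system on $[N]$
whose edges are all edges ever inserted. At a push at $v$, let $h_v$ be
$(K+1)/K^2$. For an edge $e$ touched by that push, let $h_e$ be $j/K^2$,
where $j$ is the number of its tokens at $v$ before the push. All other
clock values are zero.

To verify \eqref{eq:dom}, fix $e=uv$ and an interval, and follow the number
of tokens of $e$ at $v$. A change from $j$ to $j-1$ is a push at $v$ and
contributes $j/K^2$. A change from $j-1$ to $j$ contributes $(K-j+1)/K^2$.
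For each $j$, all but at most one change of the second kind can be paired
with changes of the first kind. Each pair contributes $(K+1)/K^2$, and the
unpaired changes contribute at most $1$ in total.

We have $H_E\ge\delta\Delta W$ and $H_V=\delta(1+\delta)W$. Since
$(1+\delta)^2\le1+3\delta$, Theorem~\ref{thm:clock} yields
\begin{equation}\label{eq:work}
  \delta^2\lambda W\le F\Bigl(M'+\sum_t\ex_\lambda(E_t)\Bigr).
\end{equation}

It remains to choose the gauges. Let $\mu_v(I)$ be the number of records
added to the log of $v$ during $I$. Edge $uv$ gets the gauges
$(\mu_u,D_j\kappa)$ and $(\mu_v,D_j\kappa)$, for $j=0,1$ and for both
values of $\ell$. It also gets $(\text{length},z_0/\kappa)$ and
$(\text{length},z_1/\kappa)$. These are ten gauges.

By (A1), $E_t$ is empty unless $t<W$. For $t<W$, the last check at $t$
rejected, and all edges of $E_t$ were present during that check. Call an
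execution of a long check a \emph{miss} if it rejects although a witness
exists.

\begin{lemma}\label{lem:excess}
$\displaystyle\sum_t\ex_\lambda(E_t)\le O(\kappa W/\ell_0)
+\sum_{\text{misses}}8\ell s$.
\end{lemma}

\begin{proof}
If $t$ is tiny, the first length gauge gives $E_t\subseteq A_0$, so
$\ex_\lambda(E_t)=0$. If $t$ is short, the second gives
$E_t\subseteq A_1$, so $\ex_\lambda(E_t)\le(\log n)^{1/3}$. There are at
most $2\kappa W/z_0$ short boundaries, so they contribute
$O(\kappa W/(\log n)^{1/6})$.

For a long boundary $q<W$, let $C_q$ be the union of all $\lambda$-cores
in $E_q$. Let $S_q$ be the set of edges of $C_q$ whose last touch up to
step $q$ lies in $I(q)$. Every edge of $E_q$ is touched in $Y(q)$, so
$|C_q|\le2s(q)$. At most $4w(q)/D_j$ vertices have
$\mu_v(Y(q))>D_j\kappa$. By (A2), the edges of $E_q$ are $D_j$-recent at
all other vertices. So if $|S_q|\ge s(q)/P$, then $C_q$ is a witness, and
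the last check at $q$ was a miss.

Now let $t$ be long. Let $q_1<\dots<q_k=t$ be the path from its root; all
these boundaries are long. Let $E_t^i$ consist of the edges of $E_t$ whose
last touch up to step $t$ is at most $q_i$, and let $E_t^0=\emptyset$.
Since $q_i\le t$ and $Y(t)\subseteq Y(q_i)$, conditions (A1) and (A2) show
that $E_t^i\subseteq E_{q_i}$. A set attaining $\ex_\lambda(E_t^i)$ is a
core, so it lies in $C_{q_i}$. Its edges outside $E_t^{i-1}$ then lie in
$S_{q_i}$. Removing those edges shows that
\[
  \ex_\lambda(E_t^i)-\ex_\lambda(E_t^{i-1})
  \le|S_{q_i}\cap(E_t^i\setminus E_t^{i-1})|.
\]
Sum this over $i$ and over all long $t$. Fix $q$ and $e\in S_q$, and let
$a\le q<a'$ be the consecutive touches of $e$ around $q$. If the pair
$(q,e)$ is counted for $t$, then $t$ is $q$ or a descendant of $q$, and
$a\le t<a'$. By (A1), $Y(t)$ contains $a$ or $a'$. There are at most
$2(\log w(q)+1)\le4\ell$ such $t$, where $\ell$ is the parameter at $q$.
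So the long boundaries contribute at most $\sum_q4\ell|S_q|$.

The boundaries $q<W$ with a given value of $w(q)$ have total size at most
$\kappa W$. So those with a given $\ell$ have total size at most
$(\ell+1)\kappa W$. The terms with $|S_q|<s(q)/\ell^3$ therefore sum to
$O(\kappa W/\ell_0)$. Every other term is at most $8\ell s(q)$ and
corresponds to a miss.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:threshold}]
Correctness and listing were established above, so we bound the time. The
first checks at all boundaries take $O(\kappa W)$ expected time in total,
by Lemma~\ref{lem:time} and the counts in the last proof. Every repeated
check follows a completed pause, and its expected cost is
$O(\mathrm{pause}(t))$. So the expected total time is
$O(\EE[\kappa W+M'])$.

The same accounting shows that the sum of $s/Q^4$ over all executions of
long checks is $O(\kappa W+M')$. Conditioned on the past, an execution is a
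miss with probability at most $Q^{-9}$, by Lemma~\ref{lem:complete}. The
last sum in Lemma~\ref{lem:excess} therefore has expectation
$O(\EE[\kappa W+M']/\ell_0)$. With \eqref{eq:work} and $\kappa\le2K\lambda$
we obtain
\[
  \EE[\kappa W]\le O(F)\,\EE[M']+O(F/\ell_0)\,\EE[\kappa W].
\]
Since $F=o(\ell_0)$ and $W<N$, it follows that
$\EE[\kappa W]=O(F\,\EE[M'])$. Finally, $N$ is a sufficiently large
polynomial. By Markov's inequality, $W$ stays below $N-1$ with high
probability.
\end{proof}

\section{Extending to unknown density}\label{sec:general}

We now prove Theorem~\ref{thm:main}.

\subsection{High-level overview}

The least \emph{threshold} is $1/2$. The threshold after $\lambda$ is the
largest multiple of $\delta/4$ that is at most $(1+\delta)\lambda$. For each
threshold $\lambda$ up to $n^{O(1)}$ we keep a copy $\mathcal D_\lambda$ of
the data structure of Theorem~\ref{thm:threshold}.

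We also maintain an integral orientation of $G$. Every vertex has a
\emph{capacity}, which is a power of two and is initially $2^9$. The copy
$\mathcal D_\lambda$ holds the edges whose head has capacity in
$(\delta\lambda,\,2^{10}\lambda]$. So each edge lies in $O(1)$ copies. An
update is processed as follows.
\begin{enumerate}
\item Delete the edge, or insert it with an arbitrary direction.
\item While some vertex $v$ has in-degree above its capacity $2^j$,
  \emph{flush} $v$: reverse $2^j$ of its incoming edges and double its
  capacity.
\item Update the copies to reflect the current heads and capacities. Let
  $c^*$ be the largest capacity, and let $\lambda^*$ be the least
  threshold with $\lambda^*\ge c^*/2^{10}$.
\item If $c^*>2^9$ and $\mathcal D_{\lambda^*}$ answers \textsc{sparse},
  halve every capacity equal to $c^*$ and return to step 2.
\end{enumerate}

\subsection{Maintaining the approximation}

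After step 3 we have $\rho(G)\le c^*$. For $\lambda\ge\lambda^*$, the edges
missing from $\mathcal D_\lambda$ are oriented with in-degree at most
$\delta\lambda$. So if $\mathcal D_\lambda$ answers \textsc{sparse}, then
$\rho(G)\le(1+5\delta)\lambda$. In particular,
\begin{equation}\label{eq:halve}
  \text{capacities are halved only when }\rho(G)\le c^*/2^8.
\end{equation}

When the update is finished, inspect the $O(1)$ thresholds in
$[\lambda^*,c^*]$. Suppose that some copy among them answers
\textsc{dense}, and let $\lambda$ be the largest such threshold. We report
$(1-12\delta)\lambda$, which is less than $\rho(G)$, and we use
$\mathcal D_\lambda$ to list subgraphs. The next threshold either exceeds
$c^*$ or answers \textsc{sparse}, so
$\rho(G)\le(1+5\delta)(1+\delta)\lambda$. The ratio is at least
$1-18\delta\ge1-\eps$. The in-degrees are at most
$c^*\le2^{10}\lambda\le2^{11}\rho(G)$.

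If none of these copies answers \textsc{dense}, then $c^*=2^9$ and
$\rho(G)\le(1+5\delta)/2$. We report $1/2$ with any single edge as the
subgraph, or $0$ if there are no edges. The guarantees of
Theorem~\ref{thm:main} hold in this case too.

\subsection{Running time analysis}

\begin{lemma}\label{lem:flush}
The flushes reverse $O(FM)$ edges in total.
\end{lemma}

\begin{proof}
Let $G_u$ be the graph after update $u$. For $i\ge0$, an
\emph{$i$-excursion} is a maximal interval $\mathcal E$ of indices with
$\rho(G_u)>2^i$. Its \emph{children} are the $(i+1)$-excursions inside it.
Take the union of the graphs $G_u$ over $u\in\mathcal E$. Let
$X_{\mathcal E}$ be the vertex set of its largest subgraph of minimum degree
at least $8\cdot2^i$. If $\mathcal E'$ is a child of $\mathcal E$, then
$X_{\mathcal E'}\subseteq X_{\mathcal E}$. Put
$\xi_{\mathcal E}=2^i|X_{\mathcal E}|$ and
$\Xi=\sum_{\mathcal E}\xi_{\mathcal E}$. Just before and just after
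$\mathcal E$, at most $\xi_{\mathcal E}$ edges lie inside $X_{\mathcal E}$.

The \emph{level} of an edge at index $u$ is the least $i$ such that the edge
is not inside $X_{\mathcal E}$ for an $i$-excursion $\mathcal E\ni u$. At
any index, the edges of level $i$ have density at most $8\cdot2^i$. This is
clear outside $i$-excursions. Inside one, it follows by peeling the
vertices not in $X_{\mathcal E}$. Levels change only at the ends of
excursions, so there are at most $2\Xi$ changes of level.

We claim that $\Xi\le M$. Fix an $i$-excursion $\mathcal E$, and let $X'$ be
the set of vertices of $X_{\mathcal E}$ that lie in no $X_{\mathcal E'}$ for
a child $\mathcal E'$. At least $4\cdot2^i|X'|$ edges of the union graph lie
inside $X_{\mathcal E}$ and meet $X'$. At most $\xi_{\mathcal E}$ of them
were present just before $\mathcal E$. The others, say $m_{\mathcal E}$ in
number, were inserted during $\mathcal E$ with level exactly $i+1$. Hence
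\[
  \xi_{\mathcal E}\le\tfrac14(\xi_{\mathcal E}+m_{\mathcal E})
  +\tfrac12\sum_{\mathcal E'\text{ child of }\mathcal E}\xi_{\mathcal E'}.
\]
An insertion is counted in at most one $m_{\mathcal E}$. Summing over
$\mathcal E$ gives $\Xi\le\frac34\Xi+\frac14M$, which proves the claim.

Call a flush of $v$ at capacity $2^j$ \emph{early} if it occurs during a
$(j-7)$-excursion $\mathcal E$ with $v\in X_{\mathcal E}$. Between two
flushes of $v$ at capacity $2^j$, its capacity is halved from $2^{j+1}$. By
\eqref{eq:halve}, this cannot happen during a $(j-7)$-excursion. So early
flushes reverse at most $2^7\Xi\le2^7M$ edges. Any other flush at capacity
$2^j$ reverses only edges of level at most $j-7$. Let $\Phi$ be the number
of reversals made by these other flushes.

Cut the lifetime of each edge whenever its level changes or an early flush
reverses it. This gives $O(M)$ pieces. For each level $i$, form a system
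whose steps are the flushes and whose edges are the pieces of level $i$. A
piece has clock value $1/2$ whenever it is reversed. A vertex has clock
value $1$ at each of its non-early flushes with $j-7\ge i$. The reversals of
a piece alternate between its endpoints, so \eqref{eq:dom} holds. The
pieces admissible at a boundary are present simultaneously, so they have no
excess at $8\cdot2^i$. Apply Theorem~\ref{thm:clock} and sum over $i$:
\[
  \frac\Phi2\le\sum_{\text{non-early flushes}}\ \sum_{i\le j-7}
  2\cdot8\cdot2^i+O(FM)\le\frac\Phi4+O(FM).
\]
Thus $\Phi=O(FM)$. The argument applies to every prefix of the execution
with at most $N$ flushes. Since $N$ is much larger than $FM$, the number of
flushes never reaches $N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We keep the vertices in buckets by capacity. In step 3, an edge changes
copies only if it was inserted, deleted or reversed, or if the capacity of
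its head changed. A vertex whose capacity changed has in-degree at most its
current capacity. Doubling a capacity from $2^j$ is accompanied by $2^j$
reversals, and every halving undoes an earlier doubling. By
Lemma~\ref{lem:flush}, the orientation therefore costs $O(FM)$ time, and
the copies receive $O(FM)$ updates in total.

By Theorem~\ref{thm:threshold}, the copies take $O(F^2M)$ expected time,
and with high probability all their answers are correct. That theorem
allows adaptive inputs, so it does not matter that the updates to a copy
depend on earlier answers. Initialization takes $O(n)$ time, including the
lookup tables. Finally, $F^2=2^{2^{O(\log^*n\,\log\log^*n)}}$.
\end{proof}

\end{document}
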